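\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}

\newcommand{\CCa}{\widehat{\mathbb C}}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\Teich}{\mathcal T}
\newcommand{\Moduli}{\mathcal M}
\newcommand{\Graphs}{\mathcal G}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\EL}{EL}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{citethm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}
\newtheorem{claim}[equation]{Claim}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

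\begin{document}
\title{The largest embedded ball in moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30F60; Secondary 32G15, 30C62, 05C80}
\keywords{Moduli space, Teichm\"uller metric, injectivity radius, Schottky groups}

\begin{abstract}
The largest Teichm\"uller ball that embeds in the moduli space of closed
genus~$g$ surfaces has radius comparable to $\log\log g$. For the lower
bound we show that every surface of genus two has covers of every large
degree~$n$ on which all quasiconformal self-maps of dilatation at most a
constant times $(\log n)^{1/12}$ are homotopic to the identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Teich_g$ be the Teichm\"uller space of a closed surface of genus
$g\ge3$, with the Teichm\"uller metric $d_\Teich=\frac12\log K$, and let
$\Moduli_g=\Teich_g/\Mod_g$ be the moduli space. How large a ball of
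$\Teich_g$ can be embedded in~$\Moduli_g$? We determine the order of
growth of the answer as $g\to\infty$.

\begin{definition}\label{def:inj}
The \emph{injectivity radius} of $\Moduli_g$ at $X\in\Teich_g$ is
\[
 \inj(X)\coloneqq\frac12\min_{\varphi\in\Mod_g\setminus\{1\}}
 d_\Teich(X,\varphi X).
\]
It is the largest radius of an open ball about~$X$ that projects
injectively to~$\Moduli_g$. We set $r_g\coloneqq\sup_X\inj(X)$.
\end{definition}

Equivalently, $\inj(X)=\frac14\log K_{\min}(X)$, where $K_{\min}(X)$ is the
least dilatation of a quasiconformal homeomorphism $X\to X$ that is not
homotopic to the identity. Thus $r_g$ measures how far a Riemann surface
can be from having a symmetry, of finite or infinite order.

\begin{theorem}\label{thm:main}
There is a constant $C$ so that, for all $g\ge3$,
\[
 \frac1{48}\log\log g-C\;\le\;r_g\;\le\;\frac12\log\log g+C.
\]
\end{theorem}

The upper bound is elementary: twist about a shortest geodesic. The
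content of Theorem~\ref{thm:main} is the lower bound. A large systole is
necessary for $\inj(X)$ to be large, but it is not sufficient. Regular
covers of a fixed surface can have arbitrarily large systole, and their
deck transformations force $\inj(X)=0$. We use irregular covers.

\begin{theorem}\label{thm:covers}
For every closed Riemann surface $S$ of genus two there is $\kappa>0$ with
the following property. For all sufficiently large~$n$, there is a
connected unbranched cover $X\to S$ of degree~$n$ with
\[
 K_{\min}(X)>\kappa(\log n)^{1/12}.
\]
\end{theorem}

\begin{remark}
By Kerckhoff's formula for $d_\Teich$ in terms of extremal length
\cite{Ker}, the conclusion says that for every non-trivial mapping
class~$\varphi$ there is a simple closed curve~$\alpha$ with
$\EL_X[\varphi(\alpha)]>\kappa(\log n)^{1/12}\EL_X[\alpha]$.
\end{remark}

The covers are pulled back from covers of a graph, and part of the proof
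is an analogous rigidity statement for graphs. Let $\FF$ be the free
group on $a$ and~$b$, and let $T$ be its Cayley tree, with edges from $u$
to $ua$ and~$ub$. The \emph{girth} of a graph is the length of its
shortest cycle.

\begin{definition}\label{def:qi}
An \emph{$M$-quasi-isometry} is a map $f\colon\FF\to\FF$ so that, for all
$u,v\in\FF$,
\[
 d(fu,fv)\le M\,d(u,v)\qquad\text{and}\qquad d(u,v)\le M\,d(fu,fv)+2M.
\]
It \emph{realizes} an automorphism $\psi$ of a subgroup $H<\FF$ if
$f(hu)=\psi(h)f(u)$ for all $h\in H$ and $u\in\FF$.
\end{definition}

\begin{theorem}\label{thm:graphs}
Let $M$ be a sufficiently large integer and suppose $\log n\ge200M^4$.
Then there is a subgroup $H<\FF$ of index~$n$ so that $H\backslash T$ has
girth greater than $32M^4$ and every automorphism of~$H$ realized by an
$M$-quasi-isometry is inner.
\end{theorem}

A graph sees only half of the homology of the corresponding surface, and
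infinitely many mapping classes act trivially on its fundamental group.
To rule these out, we lift them to a Schottky cover, where they fix the
limit set pointwise. Planarity then prevents them from moving any point
far.

\subsection{History}\label{sec:history}
The shape of $\Moduli_g$ for large~$g$ has been measured in several ways.
In the Teichm\"uller metric, Rafi and Tao \cite{RT} showed that the thick
part has diameter comparable to $\log g$. Fletcher, Kahn and Markovic
\cite{FKM} showed that it takes $g^{2g}$ balls of a fixed radius to cover
the thick part, up to an exponential factor. Penner \cite{Pen} showed
that the shortest closed geodesic has length comparable to $1/g$. For the
Weil--Petersson metric, see Cavendish and Parlier \cite{CP} on the
diameter, and Wu \cite{Wu} on the greatest distance to the boundary.

These results do not produce large embedded balls, and we know of no
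earlier proof that $r_g$ is unbounded. The corresponding question for
locally symmetric spaces goes back to Kazhdan and Margulis \cite{KM}, who
found an embedded ball of definite radius in every quotient of a given
symmetric space of non-compact type.

Each of the three parts of our proof has predecessors. The homomorphisms
from a surface group to~$\FF$ that we use come from Baumslag's proof that
surface groups are residually free \cite{Bau}; see also \cite{BGSS}.
Lemma~\ref{lem:baumslag} is a quantitative version of the kind given by
Solie \cite{Sol} and by Louder and Magee \cite{LM}.

Bounding the displacement of a quasiconformal map with identity boundary
values is a problem of Teichm\"uller \cite{Tei}. Vuorinen and Zhang
\cite{VZ} and Zhou and Rasila \cite{ZR} give bounds under various
hypotheses on the domain. We need a bound that is polynomial in~$K$ and
uniform over our domains, and we prove one directly.

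Random regular graphs have no non-trivial automorphisms, by work of
Bollob\'as \cite{Bol} and McKay and Wormald \cite{MW}. Kim, Sudakov and Vu
\cite{KSV} and Goldreich and Wigderson \cite{GW} proved robust versions in
large degree, for permutations that preserve most edges. A quasi-isometry
need not preserve any edge, so Theorem~\ref{thm:graphs} needs a different
count. We use McKay's switching method \cite{McK} and, as in \cite{FKM},
we compare a factorial number of covers with an exponential amount of
local data.

\subsection{Organization}\label{sec:organization}
Section~\ref{sec:setting} collects the classical results we use and
proves the upper bound in Theorem~\ref{thm:main}.
Section~\ref{sec:schottky} constructs Schottky covers of~$S$ with large
systole, and Section~\ref{sec:displacement} treats maps that fix their
limit sets. Section~\ref{sec:graphs}, which is independent of these,
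proves Theorem~\ref{thm:graphs}. Section~\ref{sec:covers} combines the
pieces to prove Theorems~\ref{thm:covers} and~\ref{thm:main}.
Section~\ref{sec:problems} lists what remains open.

\section{Quasiconformal setting}\label{sec:setting}

\begin{convention}
Hyperbolic metrics have curvature $-1$, and quasiconformal maps preserve
orientation. The \emph{systole} $\sys(Y)$ of a hyperbolic surface is the
infimum of the lengths of its non-contractible loops. The letter $C$
denotes a positive constant that may change from line to line. It is
absolute, except that in Sections~\ref{sec:schottky} and~\ref{sec:covers}
it may depend on~$S$.
\end{convention}

\subsection{Distortion}

\begin{citethm}[see \cite{EMM}]\label{thm:qi}
If $F$ is a $K$-quasiconformal homeomorphism between hyperbolic surfaces,
then $d(Fx,Fy)\le K\bigl(d(x,y)+\log4\bigr)$ for all $x$ and~$y$.
\end{citethm}

Applied along an orbit in~$\HH^2$, this shows that conjugation by a lift
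of~$F$ multiplies translation lengths by at most~$K$.

\begin{citethm}[Teichm\"uller; see {\cite[Chapter~III]{Ahl}}]\label{thm:teich}
If a $K$-quasiconformal homeomorphism $F$ of $\CCa$ fixes $0$, $1$
and~$\infty$, then it moves every other point a distance at most $\log K$
in the hyperbolic metric of $\mathbb C\setminus\{0,1\}$.
\end{citethm}

We use two standard bounds on hyperbolic densities \cite{BP}. The density
of a hyperbolic domain $\CCa\setminus\Lambda$ at a finite point~$z$ is at
most $2/\dist(z,\Lambda)$. The density of $\mathbb C\setminus\{0,1\}$ is at
least $1/\bigl(|z|(|\log|z||+C_0)\bigr)$, for an absolute constant~$C_0$.

\begin{lemma}\label{lem:holder}
Let $q_1,q_2,q_3$ be points of the closed unit disk at mutual distance at
least $1/10$, and let $F$ be a $K$-quasiconformal homeomorphism of $\CCa$
fixing all three. If $|F(v)-q_i|\ge1/10$, then $|v-q_i|\ge e^{-CK}$.
\end{lemma}

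\begin{proof}
Take $i=1$. We may assume that $v$ is none of the three points. Let $A$
be the M\"obius map taking $(q_1,q_2,q_3)$ to $(0,1,\infty)$. These maps
form a compact family, so they are uniformly bi-Lipschitz in the
spherical metric. In particular $|AF(v)|\ge s$ for an absolute
$s\in(0,1)$, and it suffices to bound $r=|A(v)|$ from below. If $r<s$,
Theorem~\ref{thm:teich} gives
\[
 \log K\ge\int_r^s\frac{dt}{t(\log(1/t)+C_0)}
 =\log\frac{\log(1/r)+C_0}{\log(1/s)+C_0},
\]
so $\log(1/r)\le CK$.
\end{proof}

\subsection{Uniformization by Schottky groups}

\begin{citethm}[Koebe; see {\cite[Chapter~IV]{AS}}]\label{thm:koebe}
Identify a closed Riemann surface $S$ of genus at least two with the
boundary of a handlebody~$V$. The cover of~$S$ corresponding to
$\ker(\pi_1S\to\pi_1V)$ is conformally equivalent to the domain of
discontinuity $\Omega\subset\CCa$ of a Schottky group, which acts as the
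deck group. Every conformal embedding $\Omega\to\CCa$ is the restriction
of a M\"obius map.
\end{citethm}

\begin{lemma}\label{lem:extend}
With $\Omega$ as in Theorem~\ref{thm:koebe}, let $F\colon\Omega\to\Omega$
be a $K$-quasiconformal homeomorphism commuting with a finite-index
subgroup $H$ of the deck group. Then $F$ extends to a $K$-quasiconformal
homeomorphism of~$\CCa$ that fixes $\CCa\setminus\Omega$ pointwise.
\end{lemma}

\begin{proof}
Let $W$ be a quasiconformal homeomorphism of $\CCa$ whose Beltrami
coefficient is that of~$F$ on~$\Omega$ and zero elsewhere. Then
$W\circ F^{-1}$ is conformal on~$\Omega$, hence M\"obius, and this gives the
extension. The extension commutes with~$H$, so it fixes the attracting
fixed point of every non-trivial element of~$H$. Those points are dense
in the limit set.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Every $X\in\Teich_g$ satisfies $K_{\min}(X)\le(1+3\sys X)^2$.
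Consequently $r_g\le\frac12\log\log g+C$.
\end{proposition}

\begin{proof}
Let $\gamma$ be a shortest closed geodesic, of length~$\ell$; it is simple.
An arc from $\gamma$ to itself that is not homotopic into~$\gamma$ can be
closed up to a non-contractible loop by adding at most half of~$\gamma$.
So it has length at least $\ell/2$, and $\gamma$ has an embedded collar of
half-width $\ell/4$. Using the collar lemma \cite[Theorem~4.1.1]{Bus} when
$\ell<1$, we get a collar of half-width $1/4$ in all cases. Its modulus is
$(2/\ell)\arctan\sinh(1/4)\ge1/(3\ell)$.

In flat coordinates on this collar, the Dehn twist about~$\gamma$ is
represented by a shear $(x,y)\mapsto(x+ty,y)$ with $|t|\le3\ell$, whose
dilatation is at most $(1+|t|)^2$. Finally, $\ell\le2\log(4g-2)$
\cite[Lemma~5.2.1]{Bus}.
\end{proof}

\section{Schottky covers with large systole}\label{sec:schottky}

Fix a genus two surface $S=\Gamma\backslash\HH^2$, and view it topologically
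as the double of a one-holed torus~$\Sigma$. Then
\[
 \Gamma=\langle a,b,a',b'\mid[a,b]=[a',b']\rangle.
\]
Write $c=[a,b]=aba^{-1}b^{-1}$, and write $|\cdot|$ for word length.

\begin{definition}
For an integer $m\ge0$, let $\rho_m\colon\Gamma\to\FF$ be the surjection
\[
 a\mapsto a,\qquad b\mapsto b,\qquad
 a'\mapsto c^mac^{-m},\qquad b'\mapsto c^mbc^{-m}.
\]
Set $N_m\coloneqq\ker\rho_m$ and $\Omega_m\coloneqq N_m\backslash\HH^2$.
\end{definition}

The map $\rho_0$ is induced by the inclusion of $S$ as the boundary of the
handlebody $\Sigma\times[0,1]$, and $\rho_m$ is its composition with the
$m$th power of the Dehn twist about~$\partial\Sigma$. Therefore
Theorem~\ref{thm:koebe} applies to~$\Omega_m$, with deck group~$\FF$. The
group $N_m$ is generated by the $\Gamma$-conjugates of
\begin{equation}\label{eq:relators}
 (a')^{-1}c^mac^{-m}\qquad\text{and}\qquad(b')^{-1}c^mbc^{-m}.
\end{equation}

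\begin{lemma}\label{lem:baumslag}
Every non-trivial $\gamma\in N_m$ has $|\gamma|>m/2$.
\end{lemma}

\begin{proof}
We first show the following. If $v\in\FF\setminus\langle c\rangle$ and
$|i|,|j|\ge|v|$, then the reduced word for $c^ivc^j$ is non-empty, begins
with the first letter of~$c^i$, and ends with the last letter of~$c^j$.

Let $A\subset T$ be the axis of~$c$, which passes through~$1$. The eight
two-letter subwords of the cyclic words $c$ and $c^{-1}$ are distinct, so
$A$ and $vA$ share at most one edge. Hence the nearest-point projection
of $vA$ to~$A$ lies within $|v|+1$ of~$1$, and the projection of $A$ to
$vA$ lies within $|v|+1$ of~$v$. Both $4|i|$ and $4|j|$ exceed $|v|+1$. So
the geodesic from $c^{-i}$ to $vc^j$ starts along~$A$ towards~$1$ and ends
along $vA$ going away from~$v$, as claimed.

Now let $\gamma\ne1$ have $|\gamma|\le m/2$. Split a shortest word
for~$\gamma$ into syllables lying alternately in $\langle a,b\rangle$ and
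$\langle a',b'\rangle$. A syllable that is a power of~$c$ can be rewritten
in the other factor without increasing its length, and then merged with
its neighbors. If repeating this leaves a single syllable, then
$\rho_m(\gamma)\ne1$, as $\rho_m$ is injective on each factor. Otherwise
$\rho_m(\gamma)\in\langle c\rangle w\langle c\rangle$, where
\[
 w=v_1c^{\pm m}v_2c^{\pm m}\cdots c^{\pm m}v_k,\qquad
 v_i\notin\langle c\rangle,\quad|v_i|\le\lfloor m/2\rfloor.
\]
Cut each $c^{\pm m}$ into two powers with exponents of the same sign and
of size at least $\lfloor m/2\rfloor$. For $|i|,|j|\ge m$, this writes
$c^iwc^j$ as a product of blocks of the kind just considered. Since $c$
is cyclically reduced, there is no cancellation between the reduced
blocks, and so $c^iwc^j\ne1$. It follows that $w\notin\langle c\rangle$, and
hence that $\rho_m(\gamma)\ne1$.
\end{proof}

Fix $o\in\HH^2$, and let $x_0$ be its image in~$\Omega_m$. The orbit
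$\Gamma o$ is $C$-dense, and $|\gamma|\le C(d(o,\gamma o)+1)$ by the
\v Svarc--Milnor lemma. In particular,
\begin{equation}\label{eq:conjugate}
 \min_{\delta\in\Gamma}|\delta\gamma\delta^{-1}|\le C(\ell(\gamma)+1),
\end{equation}
where $\ell(\gamma)$ is the translation length of~$\gamma$.

\begin{proposition}\label{prop:schottky}
For $m\ge1$ we have $\sys(\Omega_m)\ge m/C-1$. The orbit $\FF x_0$ is
$C$-dense in~$\Omega_m$, and for $u,v\in\FF$,
\[
 d_{\Omega_m}(ux_0,vx_0)\le C\,d_T(u,v),\qquad
 d_T(u,v)\le Cm\bigl(d_{\Omega_m}(ux_0,vx_0)+1\bigr).
\]
The constant $C$ does not depend on~$m$.
\end{proposition}

\begin{proof}
The systole bound follows from Lemma~\ref{lem:baumslag} and
\eqref{eq:conjugate}, and density from that of~$\Gamma o$. The first
displayed inequality holds because $\rho_m$ fixes $a$ and~$b$. For the
second, choose $\gamma\in\rho_m^{-1}(u^{-1}v)$ with
$d(o,\gamma o)=d_{\Omega_m}(ux_0,vx_0)$, and use
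$|\rho_m(\gamma)|\le(8m+1)|\gamma|$.
\end{proof}

\section{Maps that fix the limit set}\label{sec:displacement}

The shape of $\Omega_m$ changes with~$m$, so we need an estimate that uses
nothing about the domain except its systole.

\begin{proposition}\label{prop:displacement}
There is an absolute constant $C_1$ with the following property. Let
$\Omega=\CCa\setminus\Lambda$ be a hyperbolic domain with $\sys(\Omega)>120$,
and let $F$ be a $K$-quasiconformal homeomorphism of~$\CCa$ that fixes
$\Lambda$ pointwise. Then $d_\Omega(x,Fx)\le C_1K^2$ for all $x\in\Omega$.
\end{proposition}

\begin{proof}
We will join $x$ to $\Lambda$ by a tripod, show that the tripod meets its
image, and estimate where this happens.

Conjugate by a M\"obius map so that $x=\infty$, the set $\Lambda$ has
diameter~$1$, and $0,1\in\Lambda$. Then $\Lambda$ lies in the closed unit disk
and in $[0,1]\times[-1,1]$. Some $z_2\in\Lambda$ has real part in
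$[1/3,2/3]$. Indeed, otherwise the boundary of $[-1/2,1/2]\times[-2,2]$
stays at distance at least $1/6$ from~$\Lambda$. It then has hyperbolic
length at most~$120$, although it separates $0$ from~$1$. Set $z_1=0$ and
$z_3=1$.

For $i=1,2,3$, come down the vertical line through $z_i$ from infinity, and
stop at the first point $p_i$ with $\dist(p_i,\Lambda)=1/10$. Let $q_i$ be a
point of $\Lambda$ nearest to~$p_i$. Let $\tau_i$ be the arc that runs from
$\infty$ down to~$p_i$ and then straight to~$q_i$. Its finite part lies in
the strip $|\Re(z-z_i)|\le1/10$, and these three strips are more than
$1/10$ apart.

On the vertical part of $\tau_i$ the distance to $\Lambda$ is at least
$1/10$, and on the last segment it equals $|z-q_i|$. Points with $|z|\ge2$
are within hyperbolic distance $\log3$ of~$\infty$. Integrating the upper
bound on the density, we get
\begin{equation}\label{eq:leg}
 d_\Omega(x,z)\le C+2\log^+\frac1{|z-q_i|}
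 \qquad\text{for }z\in\tau_i\setminus\{q_i\}.
\end{equation}

\begin{claim}\label{claim:cross}
There are $i\ne j$ with $\tau_i\cap F(\tau_j)\ne\emptyset$.
\end{claim}

\begin{proof}
Suppose not. Then $x$ lies on no $F(\tau_j)$, and $Fx$ lies on no~$\tau_i$.
Follow $\tau_i$ from~$x$ until it first meets $F(\tau_i)$, which happens at
$q_i$ at the latest. Then follow $F(\tau_i)$ back to~$Fx$. This gives three
arcs from $x$ to $Fx$ with disjoint interiors. In the oriented sphere,
three such arcs have opposite cyclic orders at their two endpoints. But
they agree with the $\tau_i$ near~$x$ and with the $F(\tau_i)$ near~$Fx$,
and $F$ preserves orientation.
\end{proof}

Take $u\in\tau_i$ and $v\in\tau_j$ with $i\ne j$ and $u=F(v)$. Neither point
is in~$\Lambda$, since otherwise $q_i=u=v=q_j$. We have $|u-q_j|\ge1/10$ and
$|v-q_i|\ge1/10$. Lemma~\ref{lem:holder}, applied to $F$ and to~$F^{-1}$,
gives $|v-q_j|\ge e^{-CK}$ and $|u-q_i|\ge e^{-CK}$. By \eqref{eq:leg},
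both $u$ and $v$ are within $CK$ of~$x$. Theorem~\ref{thm:qi} now gives
\[
 d_\Omega(x,Fx)\le d_\Omega(x,u)+d_\Omega(Fv,Fx)\le CK+K(CK+\log4).\qedhere
\]
\end{proof}

We fix such a constant $C_1\ge60$.

\begin{proposition}\label{prop:trivial}
Let $H<\FF$ have finite index, and let $F\colon\Omega_m\to\Omega_m$ be a
$K$-quasiconformal homeomorphism commuting with~$H$. If
$\sys(\Omega_m)>2C_1K^2$, then the induced map of $H\backslash\Omega_m$ is
homotopic to the identity.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:extend} and Proposition~\ref{prop:displacement}, $F$
moves every point less than half the systole. So there is a unique
shortest geodesic from $x$ to~$Fx$, and it depends continuously and
$H$-equivariantly on~$x$. Sliding along these geodesics gives the
homotopy.
\end{proof}

\section{Rigid graphs}\label{sec:graphs}

In this section we prove Theorem~\ref{thm:graphs}. Throughout, $M$ is a
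sufficiently large integer, $\log n\ge200M^4$, and
\[
 D\coloneqq4M^3,\qquad\lambda\coloneqq32M^4,\qquad\eta\coloneqq10^{-9}.
\]
Note that $\lambda\ge4(M+3)D$. We first show that a non-inner automorphism
moves a set of vertices spanning many edges. In a random graph such a set
must be large, and a count then shows that few graphs allow a large set
to be moved.

\subsection{Displacement spreads}

A \emph{branch} at a vertex $v$ of~$T$ is one of the four components of
$T\setminus\{v\}$.

\begin{lemma}\label{lem:tree}
Let $f$ be an $M$-quasi-isometry, and suppose $d(v,fv)>2D$. Then at least
two branches at~$v$ have the property that all their vertices $w$ satisfy
\[
 d(w,fw)>D+d(v,w).
\]
\end{lemma}

\begin{proof}
We start with the usual stability estimate: if $v\in[w,w']$, then $fv$ is
within $D$ of $[fw,fw']$. Let $q$ be the point of $[fw,fw']$ nearest
to~$fv$. It lies on both $[fw,fv]$ and $[fv,fw']$, so there are vertices
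$u\in[w,v]$ and $u'\in[v,w']$ whose images are within $M$ of~$q$. Then
$d(u,v)\le d(u,u')\le2M^2+2M$, and so $d(fv,q)\le2M^3+2M^2+M\le D$.

Now delete the edge of $[v,fv]$ whose endpoints are at distances $D$ and
$D+1$ from~$fv$. This splits $T$ into subtrees $T_0\ni v$ and $T_1\ni fv$.
Since $T_0$ is convex and at distance $D+1$ from~$fv$, at most one branch
at~$v$ contains a vertex that is mapped into~$T_0$. Discard that branch,
and also the branch containing~$T_1$. For $w$ in any other branch we have
$fw\in T_1$, and the geodesic $[w,fw]$ passes through~$v$. Hence
$d(w,fw)\ge d(w,v)+d(v,fv)-D$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $G=H\backslash T$ be a finite graph of girth greater than~$\lambda$.
Suppose an $M$-quasi-isometry $f$ realizes a non-inner automorphism $\psi$
of~$H$, and let $\bar f$ be the induced map on the vertices of~$G$. Then
there is a non-empty set $U$ of vertices, spanning at least $\frac43|U|$
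edges, so that $d_G(v,\bar fv)>D$ for all $v\in U$.
\end{lemma}

\begin{proof}
Put $\delta(v)=d_G(v,\bar fv)$ and $B=\{v:\delta(v)>2D\}$. Note that a
non-trivial element of~$H$ moves every vertex of~$T$ more than~$\lambda$.

Suppose $B$ is empty. Then for each $u\in\FF$ there is a unique $h_u\in H$
with $d(fu,h_uu)\le2D$. For adjacent $u$ and $u'$ we have
$d(h_uu,h_{u'}u)\le4D+M+1\le\lambda$, so $h_u$ is a constant~$h$. For
$k\in H$, both $hku$ and $\psi(k)hu$ are within $2D$ of $f(ku)$. Thus
$\psi(k)=hkh^{-1}$, contrary to assumption. So $B\ne\emptyset$.

We claim that at each $v\in B$ we can choose two edges with this property:
every non-backtracking path of length $j\le D$ that leaves $v$ along one of
them ends at a vertex~$w$ with $\delta(w)>D+j$. If $\delta(v)>\lambda/4$, any two
edges will do, because $\delta$ is $(M+1)$-Lipschitz and
$\lambda/4-(M+1)D\ge2D$. If $\delta(v)\le\lambda/4$, lift $v$ to~$T$ and compose $f$
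with an element of~$H$ so that $d(v,fv)=\delta(v)$. For $w$ within $D$ of~$v$,
\[
 d(w,fw)\le\lambda/4+(M+1)D\le\lambda/2,
\]
so this distance is unchanged on projecting to~$G$. The claim then follows
from Lemma~\ref{lem:tree}.

Let $U_1$ be the set of endpoints of these paths with $1\le j\le D-1$, over
all $v\in B$, and let $U=B\cup U_1$. Then $\delta>D$ on~$U$. The paths of
length~$D$ end in~$B$, so all four neighbors of a vertex of~$U_1$ lie
in~$U$. Each vertex of $U_0=U\setminus U_1$ has at least two neighbors
in~$U_1$. Hence $2|U_0|\le4|U_1|$, and the number of edges spanned by~$U$ is
at least $2|U_1|+|U_0|\ge\frac43|U|$.
\end{proof}

\subsection{Random graphs of large girth}

A right action of $\FF$ on $\{1,\dots,n\}$ is a pair of permutations. We
identify it with its graph, which has an edge labeled~$x$ from $v$ to $vx$
for each vertex~$v$ and each $x\in\{a,b\}$. Loops and double edges count as
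cycles. Let $\Graphs$ be the set of these graphs that have girth greater
than~$\lambda$, with the uniform probability measure. They need not be
connected.

In any such graph, at most $8\cdot3^\lambda$ edges with a given label come
within distance $\lambda$ of a given edge. Set $\beta=\lfloor\sqrt n\rfloor$,
so that $8\cdot3^\lambda\le\beta$.

\begin{lemma}\label{lem:nonempty}
The set $\Graphs$ is not empty.
\end{lemma}

\begin{proof}
We start from Margulis's construction \cite{Mar}. The matrices
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate
a free group, and words of length at most~$\lambda$ have entries of size at
most~$3^\lambda$. Reducing modulo $4^\lambda$ gives a Cayley graph of girth
greater than~$\lambda$ with at most $256^\lambda$ vertices. A suitable disjoint
union of copies has more than $8\cdot3^\lambda$ and at most
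$8\cdot3^\lambda+256^\lambda\le n$ vertices.

Now add vertices one at a time. Choose an $a$-edge and a $b$-edge more
than $\lambda$ apart, subdivide both, and identify the two new vertices. This
creates no cycle of length at most~$\lambda$.
\end{proof}

\begin{lemma}\label{lem:switch}
Any $k\le n/4$ specified labeled edges are all present in a random
$G\in\Graphs$ with probability at most $(2/n)^k$. Moreover,
\[
 |\Graphs|\ge\bigl((n-\beta)!\bigr)^2\ge(n!)^2n^{-2\beta}.
\]
\end{lemma}

\begin{proof}
Let $E$ be a set of labeled edges that is present with positive
probability, and suppose that $j<n-\beta$ of them have label~$x$. Let
$e\notin E$ be an $x$-edge from $u$ to~$v$. Both assertions follow by
iterating the inequality
\begin{equation}\label{eq:spread}
 \Pr(e\in G\mid E\subset G)\le\frac1{n-\beta-j}.
\end{equation}

To prove it, take $G\in\Graphs$ containing $E\cup\{e\}$. There are at least
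$n-\beta-j$ edges $e'\notin E$ with label~$x$ at distance more than $\lambda$
from~$e$. If $e'$ goes from $u'$ to~$v'$, replace $e$ and $e'$ by $x$-edges
from $u$ to~$v'$ and from $u'$ to~$v$. A cycle of length at most~$\lambda$ in
the new graph would contain a path in $G\setminus\{e,e'\}$ of length less
than~$\lambda$ that joins either $e$ to~$e'$ or $u$ to~$v$. Both are
impossible. So the new graph is in~$\Graphs$ and contains~$E$. Given $u$,
$v$ and~$x$, it determines both $G$ and~$e'$. This proves
\eqref{eq:spread}.
\end{proof}

\begin{lemma}\label{lem:sparse}
With probability at least $1/2$, a random $G\in\Graphs$ is connected and has
no non-empty set $U$ of at most $\eta n$ vertices that spans at least
$\frac43|U|$ edges.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:switch}, the probability that there is such a set of
size~$k$ is at most
\[
 \binom nk\,2^{2k}\Bigl(\frac{2k}n\Bigr)^{\lceil4k/3\rceil}
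 \le\Bigl(28\,(k/n)^{1/3}\Bigr)^k\le(0.028)^k.
\]
The sum over $k\ge1$ is less than $1/4$. A component with $k$ vertices spans
$2k$ edges, so this event includes the existence of a component with at
most $\eta n$ vertices.

At most $(n!)^2/\binom nk$ pairs of permutations preserve some set of
size~$k$. For $\eta n<k\le n/2$ we have $\binom nk\ge2^{\eta n}$. By
Lemma~\ref{lem:switch}, a component of size in this range occurs with
probability at most $n^{2\beta+1}2^{-\eta n}<1/4$.
\end{proof}

\subsection{Counting graphs with an approximate symmetry}

\begin{definition}\label{def:flexible}
A graph $G\in\Graphs$ is \emph{flexible} if there is a self-map $\bar f$ of
its vertex set so that
\begin{enumerate}
\item adjacent vertices have images at distance at most~$M$;
\item every vertex has at most $5^{2M}$ preimages; and
\item at least $\eta n$ vertices $v$ satisfy $d_G(v,\bar fv)>D$.
\end{enumerate}
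\end{definition}

\begin{proposition}\label{prop:flexible}
A random $G\in\Graphs$ is flexible with probability less than $1/4$.
\end{proposition}

\begin{proof}
We show that a flexible graph has a short description: many of its edges
can be erased and then recovered using~$\bar f$.

For each edge $e$, from $u$ to~$v$, choose a word $w_e$ of length at most~$M$
with $\bar f(v)=\bar f(u)w_e$. Let $P(e)$ be the set of edges on the path
that reads $w_e$ from $\bar f(u)$. Given a set $Z$ of edges, call $e$
\emph{blocked} if $\{e\}\cup P(e)$ meets~$Z$. Call a component of the graph
of unblocked edges \emph{large} if it has at least $3^M/2$ vertices.

\begin{claim}\label{claim:erase}
There is a set $Z$ of at least $\eta n/(40M^2)$ edges labeled~$a$ so that,
for every $z\in Z$, the set $P(z)$ misses~$Z$ and both endpoints of~$z$ lie
in large components.
\end{claim}

\begin{proof}
Let $E_0$ be the set of $a$-edges whose initial vertex is moved more
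than~$D$. Form $Z_0\subset E_0$ by including each edge independently with
probability $p=1/(20M^2)$, and consider blocking with respect to~$Z_0$.

Fix $z\in E_0$, with initial vertex~$u$, and condition on $z\in Z_0$. If an
edge $e$ has its initial vertex within $M+1$ of~$u$, then $P(e)$ stays
within $M(M+2)<D$ of~$\bar f(u)$, so $z\notin P(e)$. In particular $P(z)$
meets $Z_0$ with probability at most~$Mp$.

From either endpoint of~$z$ there are $3^M$ non-backtracking paths of
length~$M$ that do not start along~$z$. By the girth bound they avoid~$z$
and have distinct endpoints. Each contains a blocked edge with probability
at most $M(M+1)p$. By Markov's inequality, the probability that more than
half of them do is at most $2M(M+1)p$. So $z$ fails one of the required
conditions with probability at most
\[
 \bigl(M+4M(M+1)\bigr)p<1/2.
\]
Let $Z\subset Z_0$ consist of the edges that do not fail. Its expected size
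is at least $p\eta n/2$, and the conditions persist when $Z_0$ is replaced
by its subset~$Z$.
\end{proof}

Put $s=|Z|\le n$. For $M$ large, the number of large components is at most
$2n/3^M\le s/2$. Name each edge by its label and initial vertex, and record
the following data.
\begin{enumerate}
\item[(a)] The set $Z$ and the set of blocked edges: at most $16^n$ choices.
\item[(b)] All the words $w_e$: at most $5^{2Mn}$ choices.
\item[(c)] The terminal vertices of the edges outside~$Z$: at most
  $n^{2n-s}$ choices.
\end{enumerate}
These determine the unblocked edges, and so the large components. Next
record:
\begin{enumerate}
\item[(d)] The value of $\bar f$ at the least vertex of each large
  component: at most $n^{s/2}$ choices.
\end{enumerate}
If $e$ is unblocked, all edges of $P(e)$ are known. Reading $w_e$ forwards
or backwards therefore finds the value of $\bar f$ at one endpoint of~$e$
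from its value at the other. Thus $\bar f$ is now known on all large
components.

Let $z\in Z$ go from $u$ to an unknown vertex~$v$. Since $u$ lies in a large
component and $P(z)$ misses~$Z$, we can compute $\bar f(v)=\bar f(u)w_z$. The
vertex $v$ also lies in a large component, so it belongs to a known list of
at most $5^{2M}$ vertices. Finally record:
\begin{enumerate}
\item[(e)] The position of $v$ in that list, for each $z\in Z$: at most
  $5^{2Mn}$ choices.
\end{enumerate}

The data (a)--(e) determine~$G$. Hence the number of flexible graphs is at
most
\[
 16^n\,5^{4Mn}\,n^{2n-\eta n/(80M^2)}.
\]
Lemma~\ref{lem:switch} gives $|\Graphs|\ge n^{2n}e^{-3n}$. Since
$\log n\ge200M^4$, the proportion of flexible graphs is at most
$\exp\bigl(n(CM-2\eta M^2)\bigr)$, which is less than $1/4$ for $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
By Proposition~\ref{prop:flexible}, some $G\in\Graphs$ satisfies the
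conclusion of Lemma~\ref{lem:sparse} and is not flexible. As $G$ is
connected, $G=H\backslash T$ for a subgroup $H$ of index~$n$.

Suppose an $M$-quasi-isometry $f$ realizes a non-inner automorphism~$\psi$
of~$H$. We check that the induced map $\bar f$ satisfies
Definition~\ref{def:flexible}. Condition~(1) is immediate. If $u,v\in\FF$
and $f(u)=hf(v)$ with $h\in H$, then $f(u)=f(\psi^{-1}(h)v)$, and so
$d(u,\psi^{-1}(h)v)\le2M$. Thus the fibers of $\bar f$ have diameter at
most~$2M$, which gives~(2). The set $U$ of Lemma~\ref{lem:dense} has more
than $\eta n$ vertices by the choice of~$G$, which gives~(3). So $G$ is
flexible, a contradiction.
\end{proof}

\section{Rigid covers}\label{sec:covers}

We now return to the surface~$S$. For $H<\FF$ of index~$n$ and $m\ge1$, the
quotient
\[
 X_{m,H}\coloneqq H\backslash\Omega_m=\rho_m^{-1}(H)\backslash\HH^2
\]
is a connected cover of $S$ of degree~$n$.

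\begin{lemma}\label{lem:lift}
There is $C_2=C_2(S)\ge1$ with the following property. Let $F$ be a
$K$-quasiconformal self-homeomorphism of $X_{m,H}$, let $M\ge C_2Km$, and
suppose $H\backslash T$ has girth greater than~$M^2$. Then $F$ lifts to a
homeomorphism $\widehat F$ of~$\Omega_m$, and the automorphism
$\psi(h)=\widehat Fh\widehat F^{-1}$ of~$H$ is realized by an
$M$-quasi-isometry.
\end{lemma}

\begin{proof}
A lift of $F$ to $\HH^2$ induces an automorphism $\varphi$ of $\rho_m^{-1}(H)$.
Let $r$ be a $\Gamma$-conjugate of one of the words \eqref{eq:relators}. Its
translation length is at most~$Cm$, so that of $\varphi(r)$ is at most $CKm$.
By \eqref{eq:conjugate}, $\varphi(r)$ is conjugate in~$\Gamma$ to a word of
length at most $CKm$. Therefore $\rho_m(\varphi(r))$ is an element of~$H$ that is
conjugate in~$\FF$ to a word of length at most $CKm^2$. If $C_2$ is large
enough, this length is less than the girth, so $\rho_m(\varphi(r))=1$.

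The elements $r$ generate~$N_m$, so $\varphi(N_m)\subset N_m$. The same argument
applies to~$F^{-1}$. Thus $\varphi(N_m)=N_m$, and $F$ lifts to a
homeomorphism~$\widehat F$ of~$\Omega_m$.

By Proposition~\ref{prop:schottky}, we can choose $f,f'\colon\FF\to\FF$ with
\[
 d\bigl(f(u)x_0,\widehat F(ux_0)\bigr)\le C,\qquad
 d\bigl(f'(u)x_0,\widehat F^{-1}(ux_0)\bigr)\le C.
\]
Making the choice first on coset representatives, we can arrange that
$f(hu)=\psi(h)f(u)$. By Theorem~\ref{thm:qi} and
Proposition~\ref{prop:schottky}, both maps send adjacent vertices to
vertices at most $CKm$ apart, and $d(f'f(u),u)\le CKm$. If $C_2$ is large
enough, these bounds are at most~$M$. Then $f$ and $f'$ are $M$-Lipschitz,
and
\[
 d(u,v)\le d(f'fu,f'fv)+2M\le M\,d(fu,fv)+2M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Let $K\ge1$. By Proposition~\ref{prop:schottky}, there is a positive integer
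$m\le CK^2$ with $\sys(\Omega_m)>2C_1K^2$. Choose an integer $M$, large enough
for Theorem~\ref{thm:graphs}, with $C_2Km\le M\le CK^3$. There is a constant
$C_3=C_3(S)$ so that $\log n\ge200M^4$ whenever
\begin{equation}\label{eq:degree}
 \log n\ge C_3K^{12}.
\end{equation}
For such~$n$, let $H$ be given by Theorem~\ref{thm:graphs}, and let
$X=X_{m,H}$.

Let $F\colon X\to X$ be a $K$-quasiconformal homeomorphism. By
Lemma~\ref{lem:lift} and Theorem~\ref{thm:graphs}, it has a lift
$\widehat F$ to~$\Omega_m$ that induces an inner automorphism of~$H$. After
composing with an element of~$H$, the lift commutes with~$H$. By
Proposition~\ref{prop:trivial}, $F$ is homotopic to the identity. So
$K_{\min}(X)>K$. For large~$n$ we may take $K=(C_3^{-1}\log n)^{1/12}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, fix
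any~$S$ and apply Theorem~\ref{thm:covers} with $n=g-1$. For large~$g$ this
gives a surface $X$ of genus~$g$ with
\[
 \inj(X)=\frac14\log K_{\min}(X)\ge\frac1{48}\log\log g-C.
\]
Increasing $C$ takes care of the finitely many remaining genera.
\end{proof}

\section{Remaining problems}\label{sec:problems}

Theorem~\ref{thm:main} gives the order of growth of~$r_g$, but not the
leading constant.

\begin{problem}\label{prob:constant}
Is $r_g=\bigl(\frac12+o(1)\bigr)\log\log g$?
\end{problem}

The exponent $12$ in \eqref{eq:degree} comes from taking $m$ of order~$K^2$,
$M$ of order~$Km$, and girth of order~$M^4$. We have not optimized these
choices. However, the constant $\frac12$ would require a surface with
systole $(\log g)^{1-o(1)}$ and control of all maps with dilatation up to
$(\log g)^{2-o(1)}$. A $4$-regular graph on $g-1$ vertices has girth
$O(\log g)$, so the lifting argument of Lemma~\ref{lem:lift} does not reach
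that range.

Our surfaces are also atypical. The systole of a Weil--Petersson random
surface stays bounded in probability as $g\to\infty$ \cite{MP}. By
Proposition~\ref{prop:upper}, so does the injectivity radius of $\Moduli_g$
at that surface.

\begin{problem}\label{prob:typical}
For a Weil--Petersson random surface of large genus, is the minimum in
Definition~\ref{def:inj} attained by a Dehn twist with probability tending
to one?
\end{problem}

\end{document}
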